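\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,esint}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\rn{{\mathbb R^n}}
\def\zz{{\mathbb Z}}
\def\ch{{\mathcal H}}
\def\ce{{\mathcal E}}
\def\ez{\epsilon}
\def\bmo{{\mathrm{BMO}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Quasiconformal Jacobians and Bi-Lipschitz Parametrizations at Critical Smoothness
\footnotetext{\noindent 2020 {\it Mathematics Subject Classification:} Primary: 30C65; Secondary: 42B35, 46E35, 49Q15, 53C18.
\endgraf {\it Key words and phrases:} quasiconformal Jacobian problem, Besov space, Triebel-Lizorkin space, $Q$-curvature, bi-Lipschitz parametrization, Allard's theorem.}}
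\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12.5cm}\small
{\bf Abstract}\quad
Let $n\ge2$. We prove that a weight on $\rn$ whose logarithm lies in a scaling invariant Besov space $\dot B^s_{n/s,\,\infty}$ is comparable to the Jacobian of a quasiconformal mapping if and only if it is doubling. In particular, $e^u$ is comparable to such a Jacobian for every $u$ in $\dot W^{1,\,n}$ or $\dot F^s_{n/s,\,q}$. For logarithmic potentials we obtain the sharp mass condition with uniform constants, which extends the Bonk-Lang theorem to $Q$-curvature. A related argument gives the endpoint case of Allard's regularity theorem: an integral $n$-varifold with mean curvature in $L^n$ is a bi-Lipschitz disc near each point of density one.
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

Let $n\ge2$. A homeomorphism $f$ of $\rn$ is {\it $K$-quasiconformal} if $f\in W^{1,\,n}_{\rm loc}$ and $|Df|^n\le KJ_f$ almost everywhere. A {\it weight} is a locally integrable function that is positive almost everywhere. We call a weight $w$ a {\it quasiconformal Jacobian}, with constant $K$, if some $K$-quasiconformal mapping $f$ of $\rn$ satisfies
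$$K^{-1}w\le J_f\le Kw\quad\hbox{almost everywhere}.$$
Such a weight is {\it doubling}: $w(2B)\le Cw(B)$ for all balls $B$, where $w(B)\equiv\int_Bw$.

The quasiconformal Jacobian problem of David and Semmes \cite{ds} asks which weights arise in this way. Equivalently, it asks when the conformal deformation of $\rn$ by $w^{1/n}$ is bi-Lipschitz equivalent to $\rn$. The strong $A_\infty$ condition of \cite{ds} is necessary. Semmes \cite{se} and Laakso \cite{la} showed that it is not sufficient, and Bishop \cite{bi} showed that even the $A_1$ condition is not sufficient.

Reimann \cite{re} proved that $\log J_f\in\bmo$ and that $\bmo$ is quasiconformally invariant. Between $\dot W^{1,\,n}$ and $\bmo$ lie the scaling invariant spaces $\dot F^s_{n/s,\,q}$ and $\dot B^s_{n/s,\,q}$ with $s\in(0,1)$. Koskela, Yang and Zhou \cite{kyz} described these spaces by pointwise inequalities and deduced that the former are quasiconformally invariant for $q>n/(n+s)$; see also \cite{bss}, and see \cite{kkss} for the different behavior of the latter. So quasiconformal mappings act on this scale. Our question is whether the functions of the scale in turn generate quasiconformal mappings, as logarithms of their Jacobians.

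Bonk, Heinonen and Saksman \cite{bhs04} proved that $e^u$ is a strong $A_\infty$ weight when $u$ lies in a critical Sobolev or Bessel potential space, and Costea \cite{co} obtained a Besov space version. For $n=2$, it is shown in \cite{bhs04} that $e^u$ is a quasiconformal Jacobian. The case $n\ge3$ was left open, already for $\nabla u\in L^n$. The following theorem answers the question on the whole scale.

\begin{thm}\label{t1.1}
Let $n\ge2$ and $s\in(0,1)$.

(i) A weight $w$ with $\log w\in\dot B^s_{n/s,\,\infty}(\rn)$ is a quasiconformal Jacobian if and only if it is doubling.

(ii) If $u$ belongs to $\dot W^{1,\,n}(\rn)$, to $\dot F^s_{n/s,\,q}(\rn)$ with $q\in(0,\infty]$, or to $\dot B^s_{n/s,\,q}(\rn)$ with $q\in(0,\infty)$, then $e^u$ is a quasiconformal Jacobian.

The constants depend only on $n$, $s$, $q$, the norm and, in (i), the doubling constant.
\end{thm}

A second much studied class consists of the logarithmic potentials
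$$u_\mu(x)\equiv\int_\rn\log\frac{1+|y|}{|x-y|}\,d\mu(y)$$
of finite signed measures $\mu$. In the plane, $2\pi\mu$ is the curvature of the metric $e^{2u_\mu}|dx|^2$. Bonk and Lang \cite{bl}, improving a theorem of Fu \cite{fu}, showed that this metric is bi-Lipschitz to the Euclidean one if $\mu^+(\rr^2)<1$. For general $n$, Bonk, Heinonen and Saksman \cite{bhs08} used quasiconformal flows to treat measures of small total variation. Wang \cite{w12} removed the smallness for smooth metrics, with constants depending on the metric. In \cite{w15} she proved the strong $A_\infty$ property with constants depending only on the masses of $\mu^+$ and $\mu^-$. We obtain the bi-Lipschitz statement with the same uniformity.

\begin{thm}\label{t1.2}
Let $n\ge2$, and let $\mu$ be a signed measure on $\rn$ with $\mu^+(\rn)\le\alpha<1$ and $\mu^-(\rn)\le A<\infty$. Then $e^{nu_\mu}$ is a quasiconformal Jacobian. If $u_\mu$ is continuous, then $(\rn,e^{2u_\mu}|dx|^2)$ is bi-Lipschitz equivalent to $\rn$. The constants depend only on $n$, $\alpha$ and $A$.
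\end{thm}

For a normal conformally flat metric, $\mu$ is the $Q$-curvature measure, normalized so that the round sphere has mass $2$. The bound $\alpha<1$ is sharp: a smooth, compactly supported probability measure produces a cylindrical end.

Both theorems follow from one result, in which smoothness is replaced by a bound on the size of the set where $\log w$ oscillates. Let $\ch^\beta_\infty(E)$ be the infimum of $\sum_ir_i^\beta$ over all countable covers of $E$ by balls of radii $r_i$.

\begin{defn}\label{d1.1}
Let $\beta\in(0,n]$. A measurable function $u$ belongs to $\bmo^\beta(\rn)$ if for each $\delta>0$ there is $M(\delta)<\infty$ with the following property. For every ball $B$ of radius $r$, there are $c\in\rr$ and $E\subset B$ such that $\ch^\beta_\infty(E)\le\delta r^\beta$ and $|u-c|\le M(\delta)$ almost everywhere on $B\setminus E$.
\end{defn}

This is a variant of the $\beta$-dimensional $\bmo$ of Chen and Spector \cite{cs}. For $\beta=n$ it is the usual $\bmo$. Every doubling weight satisfies, for some $a\in(0,1]$ and $C_0\ge1$,
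\begin{equation}\label{e1.1}
w(B')\le C_0\,(r'/r)^{na}\,w(B)
\end{equation}
whenever $B'$ and $B$ are intersecting balls of radii $r'\le r$.

\begin{thm}\label{t1.3}
Let $n\ge2$ and $0<\beta<a\le1$. Let $w$ be a doubling weight satisfying \eqref{e1.1}, with $\log w\in\bmo^\beta(\rn)$. Then $w$ is a quasiconformal Jacobian. The constant depends only on $n$, $\beta$, $a$, $C_0$, the doubling constant and the function $M(\cdot)$.
\end{thm}

The statement is false for $a=1$ and every $\beta>1$; see Remark \ref{r3.1}. We do not know what happens for $a\le\beta\le1$, and we do not solve the Jacobian problem for arbitrary weights.

The extrinsic counterpart of the Jacobian problem asks when an $n$-dimensional set in $\rr^N$ has bi-Lipschitz coordinates. Call the image of an open ball of $\rn$ under an $L$-bi-Lipschitz mapping an {\it $L$-bi-Lipschitz disc}. Allard \cite{al} proved that a varifold with density ratio close to one and mean curvature in $L^p$, $p>n$, is locally a $C^{1,\,1-n/p}$ graph. The scaling invariant case $p=n$ is understood for surfaces. Toro \cite{t94} and M\"uller and \v Sver\'ak \cite{ms} found bi-Lipschitz coordinates when the second fundamental form is in $L^2$, and Bi and Zhou \cite{bz} did so when only the mean curvature is in $L^2$. To our knowledge, the next theorem is new for each $n\ge3$, even if the whole second fundamental form is assumed to be small in $L^n$.

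\begin{thm}\label{t1.4}
Let $2\le n<N$ and $L>1$. There is $\ez>0$ with the following property. Let $V$ be an integral $n$-varifold in $B(0,1)\subset\rr^N$ with weight $\mu$, support $\Sigma\ni0$ and generalized mean curvature $H$. Assume that
$$\mu(B(0,1))\le(1+\ez)\omega_n\quad\hbox{and}\quad\|H\|_{L^n(\mu)}\le\ez,$$
where $\omega_n$ is the volume of the unit ball of $\rn$. Then there is an $L$-bi-Lipschitz disc $\Delta$ with $\Sigma\cap B(0,10^{-4})\subset\Delta\subset\Sigma$.
\end{thm}

The disc need not be $C^1$, as the graph of a small multiple of $x_1\sin\log\log(10/|x|)$ shows.

We deduce Theorem \ref{t1.4} from a result of Reifenberg type. For $x\in\Sigma\subset\rr^N$ and $r>0$, set
$$b(x,r)\equiv\inf_\pi\ \sup_{y\in\Sigma\cap B(x,r)}\frac{\dist(y,\pi)}r,$$
where $\pi$ runs over the $n$-planes through $x$. We say that $\Sigma$ is {\it $\ez$-flat at $(x,r)$} if, for one such plane $\pi$, the set $\Sigma\cap B(x,r)$ lies within distance $\ez r$ of $\pi$, and $\pi\cap B(x,r)$ lies within distance $\ez r$ of $\Sigma$.

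\begin{thm}\label{t1.5}
Let $1\le n<N$ and $p\in[1,\infty)$. There are positive constants $\ez_0$ and $C$ with the following property. Let $\ez\le\ez_0$ and let $\Sigma\subset\rr^N$ be a closed set containing $0$. Assume that, for every $r\in(0,1]$,

(i) $\Sigma$ is $\ez$-flat at $(x,r)$ for all $x\in\Sigma\cap B(0,1)$;

(ii) $\sum_{x\in Z}b(x,r)^p\le\ez^p$ for every $r$-separated set $Z\subset\Sigma\cap B(0,1)$.

\noindent Then $\Sigma\cap B(0,1/100)\subset\Delta\subset\Sigma$ for some $(1+C\ez)$-bi-Lipschitz disc $\Delta$.
\end{thm}

The criteria of Toro \cite{t95} and of David and Toro \cite{dt} bound, at each point, the sum over all scales of the squared flatness numbers. Condition (ii) concerns one scale at a time and allows any finite exponent. For graphs, no smallness is needed.

\begin{thm}\label{t1.6}
Let $n\ge2$ and $s\in(0,1)$. Let $\varphi:\rn\to\rr$ be continuous with $\nabla\varphi\in\dot B^s_{n/s,\,\infty}(\rn)$; this holds, for instance, if $D^2\varphi\in L^n(\rn)$. Then the graph of $\varphi$ is bi-Lipschitz equivalent to $\rn$, with a constant depending only on $n$, $s$ and the norm of $\nabla\varphi$.
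\end{thm}

We construct every mapping one coordinate at a time, as the solution of a system of pointwise inequalities $g(y)-g(x)\le c(x,y)$. Such a system is solvable when $c$ has a nonnegative sum along each closed polygon. For Theorem \ref{t1.3}, this reduces the problem to showing that no closed polygon spends almost all of its weighted length moving inside a fixed cone (Proposition \ref{p3.1}).

For Theorems \ref{t1.5} and \ref{t1.6}, the required estimate (Proposition \ref{p4.1}) is a discrete form, valid on arbitrary sets, of the circulation inequality of Bourgain, Brezis and Mironescu \cite{bbm}; see also \cite{bb,vs,st}. Its proof cuts curves along short chords, as Hernandez and Spector \cite{hs} do. The case $D^2\varphi\in L^n$ of Theorem \ref{t1.6} could also be obtained by applying \cite{bb} to the matrix field used in our proof.

Section \ref{s2} shows that the functions in Theorems \ref{t1.1} and \ref{t1.2} lie in every $\bmo^\beta$. Section \ref{s3} proves Theorems \ref{t1.1}--\ref{t1.3}, Section \ref{s4} proves Theorems \ref{t1.5} and \ref{t1.6}, and Section \ref{s5} proves Theorem \ref{t1.4}.

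We close with some {\it conventions}. The letter $C$ stands for constants that depend only on the data of the statement at hand, and $A\sim B$ means $C^{-1}A\le B\le CA$. Euclidean balls are open. A set is {\it $r$-separated} if its points have mutual distances at least $r$. A {\it polygon} is a finite sequence $x_0,\dots,x_m$ in which consecutive points differ. It is {\it closed} if $x_m=x_0$, and $m=0$ is allowed. Its {\it edges} are the ordered pairs $e=(x_{i-1},x_i)$, counted with multiplicity. We identify an edge with the corresponding segment, whose length is $|e|$. To {\it replace a subpolygon by its chord} is to delete its intermediate vertices, and also one endpoint if the two endpoints coincide.

\section{Some properties of $\bmo^\beta(\rn)$}\label{s2}

In this section we verify the hypotheses of Theorem \ref{t1.3} for Besov functions and for logarithmic potentials. For a function $\phi$ on a subset of a Euclidean space, $p\in[1,\infty)$ and $k\in\zz$, set
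$$\|\phi\|_{p,\,k}\equiv\sup\Big\{\Big(\sum_{x\in Z}|\phi(x)|^p\Big)^{1/p}:\ Z\hbox{ is $2^{-k}$-separated}\Big\}.$$
Note that $\sup|\phi|\le\|\phi\|_{p,\,k}\le\|\phi\|_{p,\,k+1}$.

\begin{lem}\label{l2.1}
Let $l\in\zz$ and suppose that $\|\phi_k\|_{p,\,k}\le A$ for all $k\ge l$. Then, for all $\beta,\lambda>0$,
$$\ch^\beta_\infty\Big(\Big\{\sum_{k\ge l}|\phi_k|>\lambda\Big\}\Big)\le C(p,\beta)\,(A/\lambda)^p\,2^{-l\beta}.$$
\end{lem}

\begin{proof}
Let $\lambda_k\equiv c\lambda2^{-(k-l)\beta/(2p)}$, where $c=c(p,\beta)$ is chosen so that $\sum_{k\ge l}\lambda_k=\lambda$. The set in question lies in the union of the sets $\{|\phi_k|>\lambda_k\}$. A maximal $2^{-k}$-separated subset of $\{|\phi_k|>\lambda_k\}$ has at most $(A/\lambda_k)^p$ points, and the balls of radius $2^{-k}$ around them cover this set. It remains to sum $(A/\lambda_k)^p2^{-k\beta}$ over $k\ge l$.
\end{proof}

We use the pointwise description of Besov spaces from \cite[Theorem 1.2]{kyz}. Let $s\in(0,1)$, $p=n/s$ and $q\in(0,\infty]$. Each element of $\dot B^s_{p,\,q}(\rn)$ has a locally integrable representative $u$ for which there are functions $g_k\ge0$ with $\|\{\|g_k\|_{L^p}\}_{k}\|_{\ell^q}\le C\|u\|_{\dot B^s_{p,\,q}}$ such that, off a null set,
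\begin{equation}\label{e2.1}
|u(x)-u(y)|\le|x-y|^s[g_k(x)+g_k(y)]\quad\hbox{if }2^{-k-1}\le|x-y|<2^{-k}.
\end{equation}
This representative is unique up to an additive constant, and it is the one meant throughout. Write $u_k(x)\equiv\fint_{B(x,2^{-k})}u$.

\begin{lem}\label{l2.2}
Let $u$ be as above, with $q\ge1$. Then $\|u\|_{\bmo}\le C\|u\|_{\dot B^s_{p,\,q}}$. Moreover, there are numbers $A_k$ with $\|\{A_k\}_k\|_{\ell^q}\le C\|u\|_{\dot B^s_{p,\,q}}$ such that
$$\|u_{k+1}-u_k\|_{p,\,k}\le A_k,\qquad|u_k(x)-u_k(y)|\le A_k\quad\hbox{if }|x-y|\le2^{-k}.$$
\end{lem}

\begin{proof}
Let $o_k(x)\equiv\fint_{B(x,2^{-k})}|u-u_k(x)|$. Average \eqref{e2.1} with one point in $B(x,2^{-k})$ and the other in $B(x,2^{2-k})\setminus B(x,2^{1-k})$. Since $sp=n$, H\"older's inequality gives
$$o_k(x)\le C\sum_{j=k-3}^{k}\|g_j\|_{L^p(B(x,2^{2-k}))}.$$
By bounded overlap, $\|o_k\|_{p,\,k}\le C\sum_{j=k-3}^k\|g_j\|_{L^p}$. All the assertions follow, because $|u_{k+1}-u_k|\le2^no_k$, and $|u_k(x)-u_k(y)|\le2^{n+1}o_{k-1}(x)$ when $|x-y|\le2^{-k}$.
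\end{proof}

\begin{prop}\label{p2.1}
Let $s\in(0,1)$, $q\in[1,\infty]$ and $u\in\dot B^s_{n/s,\,q}(\rn)$. Then $u\in\bmo^\beta(\rn)$ for every $\beta\in(0,n]$. If $q<\infty$, then $e^u$ is a doubling weight. The bounds depend on $u$ only through its norm.
\end{prop}

\begin{proof}
Let $A\equiv\|\{A_k\}_k\|_{\ell^q}$, and let $B=B(z,r)$ with $2^{-l-1}<r\le2^{-l}$. Almost everywhere on $B$,
$$|u-u_l(z)|\le A+\sum_{k\ge l}|u_{k+1}-u_k|.$$
So Lemma \ref{l2.1} gives $u\in\bmo^\beta(\rn)$.

Now let $q<\infty$ and $m\ge1$. The first $m$ terms of the series add up to at most $Am^{1-1/q}$. Applying Lemma \ref{l2.1} to the remaining terms, with $\beta=n$ and $\lambda=A$, we get
$$|\{x\in B:\ |u(x)-u_l(z)|>3Am^{1-1/q}\}|\le C2^{-mn}|B|.$$
Hence $\fint_Be^{|u-u_l(z)|}\le C$. Thus $e^u$ is an $A_2$ weight, and so it is doubling.
\end{proof}

\begin{prop}\label{p2.2}
Let $\mu$ be as in Theorem \ref{t1.2}. Then $u_\mu\in\bmo^\beta(\rn)$ for every $\beta\in(0,n]$, and $e^{nu_\mu}$ is a doubling weight. The bounds depend on $\mu$ only through $\alpha$ and $A$.
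\end{prop}

\begin{proof}
Let $B=B(z,r)$. If $x\in B$ and $y\notin2B$, then $|x-y|/|z-y|\in[1/2,2]$. So there is a constant $c_B$ such that, for almost every $x\in B$,
\begin{equation}\label{e2.2}
\Big|u_\mu(x)-c_B-\int_{2B}\log\frac{3r}{|x-y|}\,d\mu(y)\Big|\le1+A.
\end{equation}
The kernel in \eqref{e2.2} is nonnegative, and the integral is bounded in absolute value by $\sum_{2^{-k}\le6r}\phi_k(x)$, where $\phi_k(x)\equiv|\mu|(B(x,2^{-k}))$. Since $\|\phi_k\|_{1,\,k}\le C$, Lemma \ref{l2.1} gives the first assertion.

Jensen's inequality with respect to the normalized restriction of $\mu^+$ to $2B$ shows that
$$\fint_Be^{n(u_\mu-c_B)}\le C\sup_{y\in2B}\fint_B\Big(\frac{3r}{|x-y|}\Big)^{n\alpha}dx\le C.$$
By \eqref{e2.2} we also have $\fint_{B/2}|u_\mu-c_B|\le C$, whence $\fint_{B/2}e^{n(u_\mu-c_B)}\ge C^{-1}$. These two bounds give the doubling property.
\end{proof}

\section{Quasiconformal Jacobians on $\rn$}\label{s3}

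In this section we prove Theorem \ref{t1.3} and derive Theorems \ref{t1.1} and \ref{t1.2}. The first lemma is the classical construction of a potential from shortest paths.

\begin{lem}\label{l3.1}
Let $c(x,y)\in\rr$ be defined for all distinct points $x,y$ of a set $X$. Suppose that the sum of $c$ over the edges of every closed polygon in $X$ is nonnegative. Then there is $g:X\to\rr$ with $g(y)-g(x)\le c(x,y)$ for all $x\ne y$.
\end{lem}

\begin{proof}
Fix $x_0\in X$. Let $g(y)$ be the infimum of the sums of $c$ along the polygons from $x_0$ to $y$. Then $g(x_0)=0$, and $g(y)\ge-c(y,x_0)$ for $y\ne x_0$, so $g$ is finite. Appending the edge $(x,y)$ to a polygon ending at $x$ gives the inequality.
\end{proof}

Until Theorem \ref{t1.3} is proved, let $w$ be as in that theorem, and set
$$d(x,y)\equiv w(B(x,|x-y|))^{1/n}.$$
By the doubling property, $d(x,y)\sim d(y,x)$.

\begin{lem}\label{l3.2}
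For each $\delta>0$ there is $M\ge1$ with the following property. For every ball $B$ of radius $r$, there are balls $B_i$ of radii $r_i$ such that $\sum_ir_i^\beta\le\delta r^\beta$ and
$$M^{-1}\frac{|x-y|}r\le\frac{d(x,y)}{w(B)^{1/n}}\le M\frac{|x-y|}r$$
whenever $x,y\in B$ and the segment $[x,y]$ is not contained in $\bigcup_iB_i$.
\end{lem}

\begin{proof}
Let $\eta\in(0,1/2)$ and $\delta'>0$ be small. Definition \ref{d1.1}, applied to $3B$, gives $c\in\rr$ and balls $D_j=B(z_j,t_j)$ with $\sum_jt_j^\beta\le\delta'r^\beta$ such that $|\log w-c|\le M'$ almost everywhere on $3B\setminus\bigcup_jD_j$. Here $M'$ does not depend on $B$.

Let $\nu$ be the measure with mass $t_j^\beta$ at $z_j$ for each $j$. Let $F$ be the set of points $z$ such that $\nu(B(z,t))>\eta t^\beta$ for some $t>0$. Then $F$ contains every ball $2D_j$. By the Vitali covering lemma, $F$ is covered by balls $B_i$ with $\sum_ir_i^\beta\le5\eta^{-1}\delta'r^\beta$.

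Let $z\in B\setminus F$ and $t\le2r$. If $D_j$ meets $B(z,t)$, then $2t_j\le|z-z_j|<t+t_j$. Hence $t_j<t$ and $z_j\in B(z,2t)$. The sum of $(t_j/t)^\beta$ over these $j$ is therefore at most $2\eta$. In view of \eqref{e1.1}, we can fix $\eta$ so small that these balls carry at most half of the Lebesgue measure and at most half of the $w$-measure of $B(z,t)$. Consequently,
$$\tfrac12e^{c-M'}\le\fint_{B(z,t)}w\le2e^{c+M'}.$$
Take $z\in[x,y]\setminus F$ and compare the values $t=|x-y|$ and $t=r$. Together with the doubling property, this gives the required inequalities. Finally, let $\delta'\equiv\eta\delta/5$.
\end{proof}

\begin{lem}\label{l3.3}
There is a metric $\rho$ on $\rn$ with $\rho\sim d$.
\end{lem}

\begin{proof}
Let $\rho(x,y)$ be the infimum of $\sum_i[d(x_{i-1},x_i)+d(x_i,x_{i-1})]$ over all polygons from $x$ to $y$. We only have to show that each such sum is at least $C^{-1}d(x,y)$.

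Let $r\equiv|x-y|$, and stop the polygon at its first vertex outside $B(x,r)$. If this vertex is outside $B\equiv B(x,2r)$, then the last edge alone gives the bound. Otherwise the stopped polygon lies in $B$, and we apply Lemma \ref{l3.2} to $B$ with $\delta=1/8$. Since $\beta<1$, we have $\sum_ir_i\le r/4$. So the radii $t\in(0,r)$ for which $\partial B(x,t)$ misses $\bigcup_iB_i$ form a set of measure at least $r/2$. Each such sphere meets an edge that is not contained in $\bigcup_iB_i$. These edges thus have total Euclidean length at least $r/2$, and Lemma \ref{l3.2} gives the bound.
\end{proof}

We write $\rho(e)\equiv\rho(x,y)$ for the {\it $\rho$-length} of an edge $e=(x,y)$. Given a unit vector $v$, we call $e$ {\it rising} if
$$\langle y-x,v\rangle\ge|y-x|/\sqrt n.$$
The next proposition is the main step.

\begin{prop}\label{p3.1}
There is $K\ge1$ such that, for every unit vector $v$ and every closed polygon,
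$$\sum_{e\ {\rm rising}}\rho(e)\le K\sum_{e\ {\rm not\ rising}}\rho(e).$$
\end{prop}

\begin{proof}
Give an edge $e$ the {\it cost} $-\rho(e)$ if it is rising, and $K\rho(e)$ otherwise. The number $K$ is chosen at the end, and no other constant depends on it. Suppose that some closed polygon has negative cost. Only finitely many closed polygons use no other vertices and have no more edges. Among them, let $\gamma$ have the least cost. We shall find one that is cheaper.

\smallskip
{\it Step 1. Choice of a scale.} Let $\theta\equiv\beta/a\in(0,1)$. Let $\sigma(z,t)$ be the total $\rho$-length of the edges of $\gamma$ that have both endpoints in $\{\rho(z,\cdot)\le t\}$. Choose a vertex $z$ and $t>0$ that maximize $\sigma(z,t)/t^\theta$.

The hypotheses are unchanged if we multiply $w$ by a constant, or translate and dilate $\rn$. So we may assume that $z=0$, $t=1$ and $w(B)^{1/n}=C_1$, where $B\equiv B(0,1)$ and $C_1\ge1$ is a fixed constant with $2d\le C_1\rho$. Put $S\equiv\sigma(0,1)>0$ and $D(R)\equiv\{\rho(0,\cdot)\le R\}$. An edge is said to be {\it in} $D(R)$ if both of its endpoints are. Then
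\begin{equation}\label{e3.1}
\sigma(z',t')\le S\,(t')^\theta\quad\hbox{for all vertices $z'$ and all }t'>0.
\end{equation}
We have $D(1)\subset B$. By \eqref{e1.1}, we also have $D(R)\subset B(0,CR^{1/a})$ for $R\ge1$, and $\rho(x,y)\le C|x-y|^a$ for $x,y\in B$.

Let $\ce$ be the family of edges of $\gamma$ in $D(1)$. Spread the mass $\rho(e)$ uniformly over each segment $e\in\ce$. This defines a measure $m$ on $B$ of total mass $S$. We claim that
\begin{equation}\label{e3.2}
m(B(x,r))\le CSr^\beta\quad\hbox{for all }x\in\rn\hbox{ and }r>0.
\end{equation}
Indeed, let $k\ge0$. The edges $e\in\ce$ that meet $B(x,r)$ and satisfy $|e|\le2^kr$ lie in a set of $\rho$-diameter at most $C(2^kr)^a$. By \eqref{e3.1}, their total $\rho$-length is at most $CS(2^kr)^\beta$. An edge with $|e|>2^{k-1}r$ has at most the fraction $2^{2-k}$ of its mass in $B(x,r)$. Since $\beta<1$, summing over $k$ gives \eqref{e3.2}.

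\smallskip
{\it Step 2. Counting the visits.} Let $1\le R'\le R/2$, and suppose that $\gamma$ has a vertex outside $D(R)$. Start $\gamma$ at that vertex. Consider the maximal strings of consecutive vertices in $D(R)$ that contain a vertex in $D(R')$. In each string, keep the part from the first to the last vertex in $D(R')$. We call the resulting subpolygons the {\it $(R',R)$-arcs}. They have no common edges, their edges are in $D(R)$, and every edge of $\gamma$ in $D(R')$ belongs to one of them. We claim that
\begin{equation}\label{e3.3}
\hbox{the number of $(R',R)$-arcs is at most }CSR^{\theta-1}.
\end{equation}

From the end of an arc, follow $\gamma$ to the first vertex outside $D(R)$. The sum of $\min\{\rho(e),R\}$ along this path is at least $R/2$. Different arcs give paths with no common edges, and all their edges start in $D(R)$. An edge that starts in $D(R)$ and has $\rho(e)\le2^kR$, where $k\ge0$, is in $D(2^{k+1}R)$. By \eqref{e3.1}, the sum of $\min\{\rho(e),R\}$ over all edges starting in $D(R)$ is therefore at most
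$$\sum_{k\ge0}2^{1-k}S(2^{k+1}R)^\theta\le CSR^\theta.$$
This proves \eqref{e3.3}.

\smallskip
{\it Step 3. Many edges near $D(1)$ are not rising.} We show that there are constants $R_1\ge2$ and $\kappa>0$ such that the total $\rho$-length $T$ of the non-rising edges of $\gamma$ in $D(R_1)$ satisfies
\begin{equation}\label{e3.4}
T\ge\kappa S.
\end{equation}

First apply Lemma \ref{l3.2} to $B$. By \eqref{e3.2}, we can take $\delta$ so small that the union of the exceptional balls has $m$-measure at most $S/4$. This gives a constant $M_1$ such that
\begin{equation}\label{e3.5}
\sum\{\rho(e):\ e\in\ce,\ \rho(e)>M_1|e|\}\le S/4.
\end{equation}
Using \eqref{e3.3}, fix $R_1\ge2$ so large that the number of $(1,R_1)$-arcs, when they are defined, is at most $S/(16\sqrt nM_1)$.

Next apply Lemma \ref{l3.2} to the ball $B(0,CR_1^{1/a})\supset D(R_1)$. For any prescribed $\delta_1>0$, we get a constant $M_2$ and balls $B_i=B(z_i,r_i)$ with $\sum_ir_i^\beta\le\delta_1$ such that
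\begin{equation}\label{e3.6}
|e|\le M_2\rho(e)\quad\hbox{for each edge $e$ in $D(R_1)$ with }e\not\subset\textstyle\bigcup_iB_i.
\end{equation}
For a unit vector $\xi$, let $I_\xi\equiv\{\langle x,\xi\rangle:\ x\in\bigcup_iB_i\}$. Choose $\xi$ uniformly at random among the unit vectors with $|\xi-v|\le1/(2\sqrt n)$. For fixed $x$, the probability that $|\langle x-z_i,\xi\rangle|<r_i$ is at most $C\min\{1,r_i/|x-z_i|\}$. By \eqref{e3.2} and $\beta<1$, the integral of this bound with respect to $m$ is at most $CSr_i^\beta$. So we can fix $\delta_1$, and then $\xi$, such that
\begin{equation}\label{e3.7}
m(\{x:\ \langle x,\xi\rangle\in I_\xi\})\le S/4.
\end{equation}

Define the $1$-Lipschitz function
$$\psi(x)\equiv\int_0^{\langle x,\xi\rangle}\chi_{\rr\setminus I_\xi}(\tau)\,d\tau,$$
and put $\psi[e]\equiv\psi(y)-\psi(x)$ for $e=(x,y)$. If $e\subset\bigcup_iB_i$, then $\psi[e]=0$. Hence \eqref{e3.6} gives $|\psi[e]|\le M_2\rho(e)$ for every edge in $D(R_1)$. If $e$ is rising, then $\langle y-x,\xi\rangle\ge|e|/(2\sqrt n)$, and so
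$$\psi[e]\ge\frac{\lambda(e)|e|}{2\sqrt n}\ge0,$$
where $\lambda(e)$ is the fraction of $e$ on which $\langle\cdot,\xi\rangle\notin I_\xi$. By \eqref{e3.5} and \eqref{e3.7}, the sum of $\lambda(e)\rho(e)$ over the rising edges $e\in\ce$ with $\rho(e)\le M_1|e|$ is at least $S/2-T$.

Now add up $\psi[e]$ over the edges of all $(1,R_1)$-arcs. Each arc has its endpoints in $B$, so it contributes at most $2$. If all vertices of $\gamma$ lie in $D(R_1)$, add over $\gamma$ instead; the sum is then zero. In both cases,
$$\frac{S/2-T}{2\sqrt nM_1}-M_2T\le\frac S{8\sqrt nM_1}.$$
This gives \eqref{e3.4} with $\kappa\equiv(4+8\sqrt nM_1M_2)^{-1}$.

\smallskip
{\it Step 4. A cheaper polygon.} Using \eqref{e3.3}, fix $R_2\ge2R_1$ so large that the number of $(R_1,R_2)$-arcs, when they are defined, is at most $\kappa S/(4R_1)$. Let $K\equiv4R_2^\theta/\kappa$.

Consider a family of edges of $\gamma$ in $D(R_2)$ that includes all the edges in $D(R_1)$. By \eqref{e3.1} and \eqref{e3.4}, its cost is at least
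\begin{equation}\label{e3.8}
K\kappa S-SR_2^\theta=\tfrac34K\kappa S.
\end{equation}
Since $\gamma$ has negative cost, it must have a vertex outside $D(R_2)$. Replace every $(R_1,R_2)$-arc that has at least one edge by its chord. By \eqref{e3.8}, the removed edges cost at least $\frac34K\kappa S$. Each chord costs at most $2KR_1$, so the added edges cost at most $\frac12K\kappa S$. The new closed polygon has no new vertices and no more edges than $\gamma$, and it is strictly cheaper. This contradicts the choice of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}]
For $i=1,\dots,n$, let $v$ be the $i$-th coordinate vector. By Proposition \ref{p3.1}, Lemma \ref{l3.1} applies to the cost used in its proof. We obtain a function $g_i$ such that $|g_i(x)-g_i(y)|\le K\rho(x,y)$ for all $x,y$, and
$$g_i(x)-g_i(y)\ge\rho(x,y)\quad\hbox{if }y_i-x_i\ge|x-y|/\sqrt n.$$
For any $x$ and $y$, some $i$ satisfies $|y_i-x_i|\ge|x-y|/\sqrt n$. Hence $f\equiv(g_1,\dots,g_n)$ satisfies
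\begin{equation}\label{e3.9}
|f(x)-f(y)|\sim w(B(x,|x-y|))^{1/n}\quad\hbox{for all }x,y\in\rn.
\end{equation}
Thus $f$ is continuous, injective and proper. By invariance of domain, it is a homeomorphism of $\rn$. By \eqref{e3.9}, the image of $B=B(x,r)$ contains, and is contained in, a ball centered at $f(x)$ of radius comparable to $w(B)^{1/n}$. So $f$ satisfies the metric definition of quasiconformality. After composing with a reflection if necessary, it satisfies the analytic definition, quantitatively; see \cite[Section 34]{va}. Moreover, $|f(B)|\sim w(B)$ for all balls $B$, and differentiation gives $J_f\sim w$ almost everywhere.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{t1.1} and \ref{t1.2}]
Quasiconformal Jacobians are doubling. Conversely, a doubling weight satisfies \eqref{e1.1} with $a$ and $C_0$ depending only on $n$ and the doubling constant. So Theorem \ref{t1.1}(i) follows from Proposition \ref{p2.1} and Theorem \ref{t1.3} with $\beta=a/2$.

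By the Sobolev-Jawerth embeddings \cite{ja}, each space in Theorem \ref{t1.1}(ii) embeds into $\dot B^{s'}_{n/s',\,q'}(\rn)$ for some $s'\in(0,1)$ and $q'\in[1,\infty)$. Hence $e^u$ is doubling by Proposition \ref{p2.1}, and (i) applies.

Theorem \ref{t1.2} follows in the same way from Proposition \ref{p2.2}. If $u_\mu$ is continuous, then \eqref{e3.9} gives $|f(x)-f(y)|\sim e^{u_\mu(x)}|x-y|$ for $y$ near $x$, locally uniformly in $x$. So the length of any curve in the metric $e^{2u_\mu}|dx|^2$ is comparable to the Euclidean length of its image, and $f$ is the required bi-Lipschitz mapping.
\end{proof}

Combined with the invariance theorem of \cite{kyz}, Theorem \ref{t1.1} shows that the Triebel-Lizorkin spaces act on the class of all quasiconformal Jacobians.

\begin{cor}\label{c3.1}
Let $n\ge2$, $s\in(0,1)$, $q\in(0,\infty]$ and $u\in\dot F^s_{n/s,\,q}(\rn)$. If $w$ is a quasiconformal Jacobian, then so is $e^uw$.
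\end{cor}

\begin{proof}
We may assume that $q=\infty$. Let $w\sim J_h$ with $h$ quasiconformal. By \cite[Theorem 1.1]{kyz}, $u\circ h^{-1}\in\dot F^s_{n/s,\,\infty}(\rn)$. Theorem \ref{t1.1} gives a quasiconformal $f$ with $J_f\sim e^{u\circ h^{-1}}$, and then $J_{f\circ h}\sim e^uw$.
\end{proof}

\begin{rem}\label{r3.1}
Let $E\subset\rn$ be a nonempty closed set of Assouad dimension less than $n$, let $t>0$, and put $w\equiv\dist(\cdot,E)^t$. Covering the neighborhoods of $E$ by equal balls shows that $\log w\in\bmo^\beta(\rn)$ for each $\beta$ larger than this dimension, and that
$$w(B(x,r))\sim r^n[r+\dist(x,E)]^t.$$
So $w$ is doubling, and \eqref{e1.1} holds with $a=1$. If the dimension of $E$ is less than $1$, then $w$ is a quasiconformal Jacobian for every $t>0$, by Theorem \ref{t1.3}. If $E$ is a line, it never is. Indeed, a quasiconformal $f$ with $J_f\sim w$ satisfies \eqref{e3.9}, so $|f(x)-f(y)|\le C|x-y|^{1+t/n}$ on $E$, and $f$ would be constant there. Thus Theorem \ref{t1.3} fails for $\beta>1$, and Theorem \ref{t1.1}(i) does not extend to $\bmo$.
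\end{rem}

\section{Bi-Lipschitz parametrizations of graphs and flat sets}\label{s4}

In this section we prove Theorems \ref{t1.5} and \ref{t1.6}. Both follow from a proposition that constructs a mapping with approximately prescribed differences. For $x\ne y$, let $k(x,y)$ be the integer $k$ with $2^{-k-1}<|x-y|\le2^{-k}$. Matrices carry the operator norm.

\begin{prop}\label{p4.1}
Let $E\subset\rr^N$, $p\in[1,\infty)$ and $\ez>0$. For $k\in\zz$, let $O_k$ be a function on $E$ with values in the $n\times N$ matrices. Assume that, for all $k$,
\begin{equation}\label{e4.1}
\|O_{k+1}-O_k\|_{p,\,k}\le\ez,\qquad|O_k(x)-O_k(y)|\le\ez\quad\hbox{if }|x-y|\le2^{-k}.
\end{equation}
Then there is $f:E\to\rn$ such that, for all distinct $x,y\in E$,
\begin{equation}\label{e4.2}
|f(y)-f(x)-O_{k(x,y)}(x)(y-x)|\le C(n,N,p)\,\ez\,|x-y|.
\end{equation}
\end{prop}

\begin{proof}
Let $\Omega(x,y)\equiv O_{k(x,y)}(x)(y-x)$ for $x\ne y$, and $\Omega(x,x)\equiv0$. For a polygon $\gamma$ with vertices in $E$, let $\Omega(\gamma)$ be the sum of $\Omega$ over its edges, and let $\ell(\gamma)$ be its Euclidean length. We claim that
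\begin{equation}\label{e4.3}
|\Omega(\gamma)|\le C_2\,\ez\,\ell(\gamma)\quad\hbox{if $\gamma$ is closed}.
\end{equation}

Let $\gamma=(x_0,\dots,x_m)$ be closed, with $m>0$. Among the subpolygons $\alpha=(x_i,\dots,x_j)$ with $i<j$ and $|x_i-x_j|\le\ell(\alpha)/2$, choose one with the fewest edges. It exists, since $\gamma$ itself qualifies, and it has at least two edges. The length of each proper subpolygon of $\alpha$ is at most twice the distance between its endpoints.

Let $\mathcal A$ consist of the edges of $\alpha$ and, if $x_i\ne x_j$, the chord $(x_i,x_j)$. Write $x_e$ for the initial point of $e$, and let $\mathcal A_k\equiv\{e\in\mathcal A:\ |e|\le2^{-k}\}$. The edges of $\mathcal A_k$ that start in a given cube of diameter $2^{-k}$ have total length at most $4\cdot2^{-k}$. Indeed, the part of $\alpha$ between the first and the last of their initial points is a proper subpolygon, so its length is at most $2\cdot2^{-k}$. Only the last edge and the chord remain to be added.

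Tile $\rr^N$ by such cubes, and split the tiling into boundedly many families of cubes at mutual distances at least $2^{-k}$. Then \eqref{e4.1} gives
$$\sum_{e\in\mathcal A_k}|O_{k+1}(x_e)-O_k(x_e)|^p\,|e|\le C2^{-k}\ez^p.$$
Let $2^{-l-1}<\ell(\alpha)\le2^{-l}$. The difference $\Omega(\alpha)-\Omega(x_i,x_j)$ does not change if we subtract the fixed matrix $O_l(x_i)$ from all the matrices involved. By \eqref{e4.1} and H\"older's inequality,
\begin{align*}
|\Omega(\alpha)-\Omega(x_i,x_j)|
&\le2\ez\,\ell(\alpha)+\sum_{k\ge l}\ \sum_{e\in\mathcal A_k}|O_{k+1}(x_e)-O_k(x_e)|\,|e|\\
&\le2\ez\,\ell(\alpha)+C\ez\sum_{k\ge l}2^{-k/p}\ell(\alpha)^{1-1/p}\le C_3\,\ez\,\ell(\alpha).
\end{align*}
Replacing $\alpha$ by its chord lowers the number of edges of $\gamma$, and lowers its length by at least $\ell(\alpha)/2$. So \eqref{e4.3} follows by induction on $m$, with $C_2\equiv2C_3$.

For each coordinate $\Omega^i$ of $\Omega$, apply Lemma \ref{l3.1} to $c(x,y)\equiv\Omega^i(x,y)+C_2\ez|x-y|$. We obtain $f^i$ with
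$$f^i(y)-f^i(x)-\Omega^i(x,y)\le C_2\ez|x-y|.$$
By \eqref{e4.1}, $|\Omega(x,y)+\Omega(y,x)|\le\ez|x-y|$. Interchanging $x$ and $y$ thus gives the corresponding lower bound, and \eqref{e4.2} holds for $f\equiv(f^1,\dots,f^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.6}]
Multiplying $\varphi$ by a positive constant changes its graph by an invertible linear mapping. So we may assume that the norm of $\nabla\varphi$ is at most a small number $\ez$. For $\xi\in\rn$, let
$$A(\xi)\equiv(I+\xi\xi^T)^{1/2}=I+\frac{\xi\xi^T}{1+\sqrt{1+|\xi|^2}}.$$
The mapping $A$ is Lipschitz, and $|A(\xi)h|^2=|h|^2+\langle\xi,h\rangle^2$. Let $\xi_k(x)$ be the mean of $\nabla\varphi$ on $B(x,2^{-k})$. By Lemma \ref{l2.2}, the matrices $O_k\equiv A(\xi_k)$ satisfy \eqref{e4.1} on $\rn$ with $C\ez$ in place of $\ez$. Let $f$ be given by Proposition \ref{p4.1}.

Since $\|\nabla\varphi\|_{\bmo}\le C\ez$, the John-Nirenberg and Morrey inequalities give
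$$|\varphi(y)-\varphi(x)-\langle\xi_{k(x,y)}(x),y-x\rangle|\le C\ez|x-y|.$$
By \eqref{e4.2}, $|f(y)-f(x)|$ therefore differs from $|(y,\varphi(y))-(x,\varphi(x))|$ by at most $C\ez|x-y|$. For small $\ez$, the mapping $(x,\varphi(x))\mapsto f(x)$ is bi-Lipschitz. It is onto $\rn$, because $f$ is continuous, injective and proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.5}]
Dilate $\Sigma$ by the factor $8$, and let $E\equiv\Sigma\cap\overline B(0,1/2)$. We identify an $n$-dimensional subspace with the orthogonal projection onto it.

\smallskip
{\it Step 1. Planes.} For $k\ge0$ and $x\in E$, let $b_k(x)\equiv b(x,2^{3-k})$, and let $Q_k(x)$ be the direction of a plane attaining this number. By (ii), $\|b_k\|_{p,\,k}\le C\ez$. If $x,y\in E$, $|x-y|\le2^{1-k}$ and $j\in\{k,k+1\}$, then
\begin{equation}\label{e4.4}
|Q_k(x)-Q_j(y)|\le C[b_k(x)+b_j(y)].
\end{equation}
Indeed, (i) provides $y_1,\dots,y_n\in\Sigma\cap B(y,2^{-k})$ such that the vectors $2^{k+1}(y_i-y)$ are within $C\ez$ of an orthonormal system. These vectors lie within $Cb_k(x)$ of $Q_k(x)$ and within $Cb_j(y)$ of $Q_j(y)$.

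Let $Z_k$ be a maximal $2^{-k}$-separated subset of $E$. Let $\{\phi_z\}_{z\in Z_k}$ be a partition of unity on $E$ by $C2^k$-Lipschitz functions, with $\phi_z=0$ outside $B(z,2^{1-k})$. Define $P_k(x)$ as the orthogonal projection of rank $n$ that is nearest to $\sum_z\phi_z(x)Q_k(z)$ in the Hilbert-Schmidt norm. The nearest point mapping is smooth near the Grassmannian. So, by \eqref{e4.4}, $P_k$ is well defined for small $\ez$, and
$$|P_k(x)-Q_k(x)|\le Cb_k(x)+C\sum_{z\in Z_k\cap B(x,2^{1-k})}b_k(z).$$
From this, \eqref{e4.4} and the Lipschitz bound for the $\phi_z$, we get
\begin{equation}\label{e4.5}
\|P_k-Q_k\|_{p,\,k}+\|P_{k+1}-P_k\|_{p,\,k}\le C\ez
\end{equation}
and
\begin{equation}\label{e4.6}
|P_k(x)-P_k(y)|\le C\ez\,2^k|x-y|\quad\hbox{if }|x-y|\le2^{-k}.
\end{equation}

\smallskip
{\it Step 2. Frames.} For nearby projections $P$ and $P'$, let $U(P,P')$ be the orthogonal factor in the polar decomposition of $P'P+(I-P')(I-P)$. It depends smoothly on $P$ and $P'$, and it satisfies $U(P,P)=I$ and $U(P,P')P=P'U(P,P')$.

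Let $P_{-1}\equiv P_0(0)$, and identify its range with $\rn$. For $k\ge0$, set
$$O_k(x)\equiv P_{-1}\,U(P_0(x),P_{-1})\,U(P_1(x),P_0(x))\cdots U(P_k(x),P_{k-1}(x)).$$
For $k<0$, set $O_k\equiv O_0$. When $k\ge0$, the matrix $O_k(x)$ maps $P_k(x)$ isometrically onto $\rn$ and vanishes on the orthogonal complement. We have $|O_{k+1}-O_k|\le C|P_{k+1}-P_k|$. By \eqref{e4.6}, we also have
$$|O_k(x)-O_k(y)|\le C\sum_{j=0}^k|P_j(x)-P_j(y)|\le C\ez\quad\hbox{if }|x-y|\le2^{-k}.$$
Since $\diam E\le1$, condition \eqref{e4.1} holds for all $k\in\zz$, with $C\ez$ in place of $\ez$. Let $f:E\to\rn$ be given by Proposition \ref{p4.1}, normalized by $f(0)=0$.

\smallskip
{\it Step 3. The disc.} For distinct $x,y\in E$, \eqref{e4.5} shows that $y-x$ lies within $C\ez|x-y|$ of $P_{k(x,y)}(x)$. By \eqref{e4.2}, $f$ is $(1+C\ez)$-bi-Lipschitz.

We claim that $f(E)$ contains every $z\in\rn$ with $|z|<1/8$. Choose $x\in E$ minimizing $t\equiv|z-f(x)|$, and suppose that $t>0$. Then $t<1/8$ and $|f(x)|<1/4$, so $|x|<3/10$. Let $2^{-k-1}<t\le2^{-k}$, and let $h$ be the vector in $P_k(x)$ with $O_k(x)h=z-f(x)$.

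As in \eqref{e4.4}, the direction of the plane given by (i) at $(x,2t)$ is within $C\ez$ of $P_k(x)$. So there is $y\in\Sigma$ with $|y-x-h|\le C\ez t$. Then $y\in E$ and $|k(x,y)-k|\le1$. By \eqref{e4.1} and \eqref{e4.2}, $|f(y)-z|\le C\ez t<t$, which contradicts the choice of $x$.

Thus $\Delta\equiv f^{-1}(B(0,1/8))$ is a $(1+C\ez)$-bi-Lipschitz disc, and it contains $\Sigma\cap B(0,1/10)$. Undoing the dilation proves the theorem.
\end{proof}

\section{Varifolds with mean curvature in $L^n$}\label{s5}

In this section we prove Theorem \ref{t1.4} by verifying the hypotheses of Theorem \ref{t1.5}. Lemmas \ref{l5.1} and \ref{l5.2} are the case $p=n$ of familiar steps in Allard's argument. We include their proofs because the usual references assume $p>n$.

Let $V$ be an integral $n$-varifold with weight $\mu$, support $\Sigma$ and approximate tangent planes $T=T(y)$. Its generalized mean curvature $H$ is defined by $\int{\rm div}_TX\,d\mu=-\int\langle H,X\rangle\,d\mu$ for all compactly supported $C^1$ vector fields $X$. For balls in the domain of $V$, set
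$$\Theta(x,r)\equiv\frac{\mu(B(x,r))}{\omega_nr^n},\qquad h(x,r)\equiv\Big(\int_{B(x,r)}|H|^n\,d\mu\Big)^{1/n}$$
and
$$E(x,r)\equiv\min_\pi\Big(r^{-n-2}\int_{B(x,r)}\dist(y,\pi)^2\,d\mu(y)\Big)^{1/2},$$
where $\pi$ runs over all affine $n$-planes. All three quantities are invariant under rescaling. Besides the monotonicity formula for stationary varifolds, we use the following facts.

\smallskip
(V1) There is $c_0>0$ such that $\Theta(x,r)\ge c_0$ whenever $x\in\Sigma$ and $h(x,r)\le c_0$; see \cite[8.3]{al}.

(V2) A sequence of integral varifolds in a ball, with bounded masses and bounded total first variations, has a subsequence that converges to an integral varifold; see \cite[6.4]{al}.

(V3) There is $\delta_0>0$ with the following property. A stationary integral varifold in $B(0,1)$ with $0\in\Sigma$ and $\Theta(0,1)\le1+\delta_0$ coincides in $B(0,\delta_0)$ with a graph of multiplicity one, whose $C^{1,\,1/2}$ norm is bounded in terms of $n$ and $N$; see \cite[Section 8]{al}.

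(V4) For every affine $n$-plane $\pi$ with direction $P$,
$$\int_{B(0,1/2)}|T-P|^2\,d\mu\le C\int_{B(0,1)}\big[\dist(y,\pi)^2+|H|^2\big]\,d\mu;$$
see \cite[8.13]{al} or \cite[22.2]{si}.

\smallskip
For $x\in\Sigma$, call $(x,r)$ {\it $\delta$-good} if $|\Theta(x,r)-1|\le\delta$ and $\Sigma$ is $\delta$-flat at $(x,r)$ with respect to a plane whose direction $P$ satisfies $\int_{B(x,r)}|T-P|^2\,d\mu\le\delta r^n$.

\begin{lem}\label{l5.1}
For each $\delta\in(0,1/4)$ there is $\ez>0$ such that, under the assumptions of Theorem \ref{t1.4}, $(x,r)$ is $\delta$-good for all $x\in\Sigma\cap B(0,1/2)$ and $r\in(0,1/16]$.
\end{lem}

\begin{proof}
We begin with two compactness statements, for $x\in\Sigma$ and balls $B(x,r)$ in the domain of $V$.

(a) For each $\delta$ there is $\delta'\in(0,\delta_0)$ with the following property. If $\Theta(x,r)\le1+\delta'$ and $h(x,r)\le\delta'$, then $(y,t)$ is $\delta$-good for all $y\in\Sigma\cap B(x,r/2)$ and $t\in[\delta r,r/4]$.

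To see this, rescale a sequence of counterexamples with $\delta'\to0$ to the unit ball. By (V2), a subsequence converges to a stationary integral varifold of mass at most $\omega_n$. By (V1), the supports converge locally in the Hausdorff distance, so $0$ is in the support of the limit. By the monotonicity formula and (V3), the limit is a plane of multiplicity one. This is a contradiction.

(b) For each $\delta'\in(0,\delta_0)$ there are $\tau\in(0,1)$ and $\ez>0$ such that $\Theta(x,r)\le1+\delta'$ and $h(x,r)\le\ez$ imply $\Theta(x,\tau r)\le1+\delta'$.

To see this, choose $\tau$ so that $\mu(\overline B(0,\tau))\le(1+\delta'/2)\omega_n\tau^n$ for all varifolds as in (V3). By (V1) and (V2), a rescaled sequence of counterexamples with $\ez\to0$ has a subsequence converging to such a varifold, which is again a contradiction.

Given $\delta$, take $\delta'$ from (a) and $\tau$ from (b). Apply (a) to $B(0,1)$, with $\min\{\delta',\tau/4\}$ in place of $\delta$. For small $\ez$, this gives $\Theta(x,t)\le1+\delta'$ for all $x\in\Sigma\cap B(0,1/2)$ and $t\in[\tau/4,1/4]$. By (b), the same bound holds for all $t\le1/4$. Applying (a) to $B(x,4r)$ now proves the lemma.
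\end{proof}

Call $(x,r)$ {\it $\delta$-regular} if $x\in\Sigma$ and $(y,t)$ is $\delta$-good for all $y\in\Sigma\cap B(x,r)$ and $t\le r$. In this case $E(x,r)\le C\delta$. Moreover, if $\delta$ is small and $\pi$ attains $E(x,r)$, then
\begin{equation}\label{e5.1}
\dist(y,\pi)\le CrE(x,r)^{2/(n+2)}\quad\hbox{for all }y\in\Sigma\cap B(x,r/2).
\end{equation}
This follows by integrating over the ball with center $y$ and radius $\frac12\min\{r,\dist(y,\pi)\}$.

\begin{lem}\label{l5.2}
There are $\tau\in(0,1/16)$, $\delta>0$ and $C$, depending only on $n$ and $N$, such that
$$E(x,\tau r)\le\tfrac12E(x,r)+Ch(x,r)$$
whenever $(x,r)$ is $\delta$-regular.
\end{lem}

\begin{proof}
The number $\tau$ is fixed at the end, and the constants below do not depend on it. If the lemma fails for $\tau$, there are varifolds $V_j$ for which $(0,1)$ is $(1/j)$-regular and
\begin{equation}\label{e5.2}
E_j(0,\tau)>\tfrac12E_j+jh_j,
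\end{equation}
where $E_j\equiv E_j(0,1)$ and $h_j\equiv h_j(0,1)$. Since $E_j(0,\tau)\le\tau^{-n/2-1}E_j$, we have $E_j>0$, $E_j\to0$ and $h_j/E_j\to0$.

Rotate $V_j$ so that a plane attaining $E_j$ has direction $P=\rn\times\{0\}$. By \eqref{e5.1} and the flatness at $(0,1)$, the sets $\Sigma_j\cap B(0,1)$ converge to $P\cap B(0,1)$ in the Hausdorff distance. From now on $j$ is large. All density ratios are less than $2$, so $\mu_j$ agrees in $B(0,1)$ with Hausdorff measure on $\Sigma_j$. By (V4) and H\"older's inequality,
\begin{equation}\label{e5.3}
\int_{B(0,1/2)}|T-P|^2\,d\mu_j\le CE_j^2.
\end{equation}

\smallskip
{\it Step 1. Lipschitz approximation.} Fix a small $\eta=\eta(n,N)>0$. Let $G_j$ be the compact set of all $y\in\Sigma_j\cap\overline B(0,1/4)$ such that
$$\int_{B(y,t)}|T-P|^2\,d\mu_j\le\eta t^n\quad\hbox{for all }t\le1/4.$$
The Vitali covering lemma, the upper density bound and \eqref{e5.3} give
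\begin{equation}\label{e5.4}
\mu_j(B(0,1/4)\setminus G_j)\le CE_j^2.
\end{equation}
Let $y\in G_j$ and $t\le1/4$. Since $(y,t)$ is $(1/j)$-good, $\Sigma_j$ is $(1/j)$-flat at $(y,t)$ with respect to a plane whose direction is within $C(n)\sqrt\eta$ of $P$. Together with the Hausdorff convergence, this shows that $G_j$ lies on the graph of a $1$-Lipschitz function $u_j:\rn\to\rr^{N-n}$.

Let $D$ be the ball of radius $1/8$ about $0$ in $\rn$. By \eqref{e5.4} and the lower density bound, $\dist(\cdot,PG_j)\to0$ uniformly on $D$. Hence $u_j\to0$ uniformly on $D$. We claim that
\begin{equation}\label{e5.5}
|D\setminus PG_j|\le CE_j^2.
\end{equation}
Let $z\in D\setminus PG_j$ and $t\equiv\dist(z,PG_j)$. Choose $y\in G_j$ with $|Py-z|=t$. The flatness at $(y,4t)$ provides $y'\in\Sigma_j\cap B(y,4t)$ with $|Py'-z|<t/2$. The ball $B(y',t/2)$ projects into $B(z,t)$, so it lies in $B(0,1/4)\setminus G_j$. Its $\mu_j$-measure is at least $C^{-1}t^n$. Applying the Vitali covering lemma to the balls $B(z,t)$, we obtain \eqref{e5.5} from \eqref{e5.4}.

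\smallskip
{\it Step 2. Harmonic approximation.} Almost everywhere on $G_j$, the plane $T$ is tangent to the graph of $u_j$. So \eqref{e5.3} and \eqref{e5.5} give $\int_D|Du_j|^2\le CE_j^2$.

Let $\zeta\in C_c^\infty(D)$, and let $v$ be a unit vector orthogonal to $P$. Take a test field $X$ supported in $B(0,1/4)$ that equals $\zeta(Py)v$ near $\Sigma_j\cap B(0,1/4)$. Then ${\rm div}_TX=\langle T\nabla\zeta,v\rangle$. On the graph, the product of this quantity with the area element equals $\langle Du_j\nabla\zeta,v\rangle+O(|\nabla\zeta||Du_j|^2)$. By \eqref{e5.4} and \eqref{e5.5},
$$\Big|\int_D\langle Du_j\nabla\zeta,v\rangle\Big|\le C(\zeta)\,(h_j+E_j^2)=o(E_j).$$
Let $\bar u_j\equiv\fint_Du_j$. By Rellich's theorem, a subsequence of $(u_j-\bar u_j)/E_j$ converges in $L^2(D)$ to a function $u$, which is harmonic and satisfies $\int_D|Du|^2\le C$. If $\ell$ is the first order Taylor polynomial of $u$ at $0$, then
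$$\int_{B(0,\tau)}|u-\ell|^2\le C\tau^{n+4}.$$

Let $\pi_j$ be the graph of $\bar u_j+E_j\ell$. The integral of $\dist(\cdot,\pi_j)^2$ over $G_j\cap B(0,\tau)$ is at most $C[\tau^{n+4}+o(1)]E_j^2$. On $\Sigma_j\cap B(0,\tau)$, the integrand tends to zero uniformly. So, by \eqref{e5.4}, its integral over $B(0,\tau)\setminus G_j$ is $o(E_j^2)$. Hence $E_j(0,\tau)\le[C\tau+o(1)]E_j$. This contradicts \eqref{e5.2} once $C\tau<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
Let $\delta>0$ be small, and let $\ez\le\delta$ be given by Lemma \ref{l5.1}. Then $(x,r)$ is $\delta$-regular for all $x\in\Sigma\cap B(0,1/4)$ and $r\le1/16$. For such $r$, choose $m\ge0$ with $\tau/16<\tau^{-m}r\le1/16$. Iterating Lemma \ref{l5.2} gives
\begin{equation}\label{e5.6}
E(x,r)\le C2^{-m}\delta+C\sum_{i=1}^m2^{-i}h(x,\tau^{-i}r).
\end{equation}

Fix $q\ge n$, depending only on $n$ and $N$, such that $\tau^{-N/q}\le3/2$. Let $Z\subset\Sigma\cap B(0,1/4)$ be $(r/2)$-separated. Then $Z$ has at most $C\tau^{-mN}$ points. The balls $B(x,\tau^{-i}r)$ with $x\in Z$ cover each point at most $C\tau^{-iN}$ times, so
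$$\sum_{x\in Z}h(x,\tau^{-i}r)^q\le\ez^{q-n}\sum_{x\in Z}\int_{B(x,\tau^{-i}r)}|H|^n\,d\mu\le C\tau^{-iN}\ez^q.$$
By \eqref{e5.6} and Minkowski's inequality,
$$\Big(\sum_{x\in Z}E(x,r)^q\Big)^{1/q}\le C\delta\Big(\frac34\Big)^m+C\ez\sum_{i=1}^m\Big(\frac34\Big)^i\le C\delta.$$
Let $p\equiv q(n+2)/2$. By \eqref{e5.1}, $b(x,r/2)^p\le CE(x,r)^q$. Therefore
$$\Big(\sum_{x\in Z}b(x,r/2)^p\Big)^{1/p}\le C\delta^{2/(n+2)}.$$

Together with Lemma \ref{l5.1}, this shows that the closure of $32\Sigma$ satisfies the hypotheses of Theorem \ref{t1.5}, with $C\delta^{2/(n+2)}$ in place of $\ez$. The exponent $p$ and the constants do not depend on $\delta$. Choosing $\delta$ small in terms of $L$ completes the proof.
\end{proof}

\end{document}
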